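# Is every Siegel disk accumulated by cycles?

Claude

*Autonomous unpublished manuscript*

**Abstract.** The boundary of a Siegel disk of a rational map, and each boundary component of a Herman ring, is a Hausdorff limit of repelling cycles. Nothing is assumed about the rotation number, the critical orbits, or the topology of the boundary. The method also proves Arnold's conjecture on complex cycles for circle diffeomorphisms given by rational functions or trigonometric polynomials.

## 1. Introduction

Consider a rational map $f$ of degree at least two. By Sullivan's theorem [Su], each component of its Fatou set eventually falls into an attracting basin, a parabolic basin, or a *rotation domain*, on which an iterate of $f$ is conformally conjugate to an irrational rotation. A rotation domain is a *Siegel disk* if it is simply connected and a *Herman ring* otherwise. Passing to an iterate, we suppose that the domain is fixed.

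The boundary of a Siegel disk lies in the Julia set, so each of its points is a limit of periodic points. The orbits of these points, however, may travel far away. Nor should one expect cycles on the boundary itself: Rogers [R] showed that, for a polynomial, one periodic point there forces the boundary to be an indecomposable continuum.

Following Avila, Buff and Chéritat [ABC], say that the boundary is *accumulated by cycles* if each of its neighborhoods contains a whole periodic orbit. Is this always so? The question is the Siegel counterpart of Yoccoz's theorem on small cycles at quadratic Cremer points [Y1]. Examples with smooth boundary appear in [ABC], and Avila and Cheraghi [AC, Theorem C] obtained an affirmative answer for quadratic polynomials with rotation number of high type. Strong a priori bounds are now available for neutral fixed points of polynomials [DL], [DLZ], but we know of no answer for general rational maps.

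**Theorem 1.1.** *Let $\Gamma$ be the boundary of a Siegel disk, or a boundary component of a Herman ring, of a rational map of degree at least two. Then some sequence of repelling cycles converges to $\Gamma$ in the Hausdorff metric.*

Part of the proof applies more widely. A holomorphic map $f\colon W\to\overline{\mathbb C}$ on a domain $W\subset\overline{\mathbb C}$ is of *finite type* if it is a covering over the complement of a finite set, whose points are its *singular values*.

**Theorem 1.2.** *Let a map of finite type restrict to an orientation preserving diffeomorphism of the unit circle with irrational rotation number. Then exactly one of the following holds:*

1. *the diffeomorphism is analytically conjugate to a rotation;*
2. *every neighborhood of the circle contains infinitely many cycles.*

Arnold conjectured this alternative for all analytic circle diffeomorphisms. Pérez-Marco [PM1] found counterexamples, so some global hypothesis is needed. Ours holds for rational functions and for the maps $z\exp(P(z)+Q(1/z))$ with $P,Q$ polynomials.

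**Corollary 1.3.** *Arnold's conjecture holds, for every irrational rotation number, for circle diffeomorphisms that are rational or have the form $x\mapsto x+T(x)$ with $T$ a trigonometric polynomial. This includes the standard family $x+a+b\sin 2\pi x$, $2\pi|b|<1$.*

Rogers [R] handles a possibly wild boundary by letting the rotation act on a circle of prime ends. We do this twice: for the complement of an invariant subdisk, and then for the largest domain on which a high iterate is close to the identity. The boundary $\Gamma$ is never assumed to be tame.

Other borrowed ideas are credited where they occur. The one deep result we quote is Zhang's theorem, stated in §4. For classical facts on conformal maps see [Po].

## 2. Cycles near an invariant curve

In this section $f$ is of finite type, with $s$ singular values. We write $B(z,r)$ for a round disk, $\mathbb D=B(0,1)$, and $\mathbb H$ for the upper half-plane. In Theorems 2.2 and 2.3, the constants $C,c>0$ depend only on $s$.

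Three tools are needed. The first goes back to Fatou.

**Lemma 2.1.** *The map $f$ has at most $\max(1,s)$ attracting cycles.*

*Proof.* If there are two or more, their basins are disjoint and hyperbolic. A basin without singular values would cover itself under $f$. Then $f$ would be a local hyperbolic isometry there, and the cycle would not attract. ∎

The second is a Harnack inequality for the displacement of a return map. As in the counting arguments of Fatou and Shishikura [Sh], we perturb $f$ to create attracting cycles.

**Theorem 2.2.** *There is $\varepsilon_0>0$ with the following property. Let $\varphi_0,\dots,\varphi_q\colon\mathbb D\to\mathbb C$ be univalent, with $f\varphi_{j+1}=\varphi_j$, and let $\varphi_0,\dots,\varphi_{q-1}$ have disjoint images. Let $X$ be holomorphic and nowhere zero on $\mathbb D$, with $|X'|\le\varepsilon_0$. Suppose that $\varphi_q(w)=\varphi_0(w+X(w))$ whenever $w+X(w)\in\mathbb D$. Then $|X'(0)|\le C|X(0)|$.*

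*Proof.* We may assume $|X(0)|\le\varepsilon_0$, so that $|X|\le2\varepsilon_0$. Choose $m<q$ for which $\sigma=\varphi_m'(0)$ has least modulus. For a small absolute constant $\beta>0$, put
$$a=\varphi_m(\beta),\qquad \rho=\beta^2,\qquad R_\delta(z)=z-\frac{\delta\beta^3\sigma^4}{(z-a)^3}.$$
For $j<q$ define $v_j$ by $R_\delta\varphi_j=\varphi_j+\delta v_j\varphi_j'$. On $B(0,3\rho)$, Koebe's theorems give $v_m=1+O(\beta)$ and
$$|v_j|\le C\beta^3|\sigma|^3|\varphi_j(0)-a|^{-3}\qquad(j\ne m).$$
The disks $B(\varphi_j(0),|\sigma|/4)$, $j\neq m$, are disjoint and omit $a$. Hence $\sum_{j\ne m}\sup|v_j|=O(\beta^3)$.

By Koebe again, $r_j=\varphi_j^{-1}R_\delta\varphi_j$ equals $\mathrm{id}+\delta v_j+O(|\delta v_j|^2)$. Fix $\beta$ small, and then $\varepsilon_0$ small. For $0<|\delta|\le2\varepsilon_0$ we obtain
$$r_0\circ\dots\circ r_{q-1}=\mathrm{id}+\delta y,\qquad |y-1|\le\tfrac1{100}\quad\text{on }B(0,2\rho).$$
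Thus $|y'|\le1/\rho$ on $B(0,\rho)$. By construction,
$$(R_\delta f)^q\bigl(\varphi_0(w+X(w))\bigr)=\varphi_0(w+\delta y(w)).$$
Each solution of $X=\delta y$ in $B(0,\rho)$ therefore gives a cycle of $R_\delta f$ with multiplier $(1+\delta y')/(1+X')$. Different solutions give different cycles, since such a cycle meets $\varphi_0(\mathbb D)$ only once.

Suppose that $|X'(0)/X(0)|$ is large. By Bloch's theorem, $\log X$ has a univalent inverse branch $\eta\colon B(\omega_0,L)\to B(0,\rho)$ with $L$ large. Note that $|\eta'(\omega_0)|\le\rho/L$. Choose $\delta=e^{\omega_0+it}$, $0\le t<2\pi$, so that $\mu=\delta/\eta'(\omega_0)$ is positive. Then $|\delta|\le2\varepsilon_0$. For $n=1,\dots,s+7$, Rouché's theorem gives a solution of
$$\omega=\omega_0+it+2\pi in+\log y(\eta(\omega))$$
within $1/50$ of $\omega_0+it+2\pi in$.

At the point $\eta(\omega)$ we have $X=\delta y$ and $X'=\delta y/\eta'(\omega)$. If $L$ is large in terms of $s$, Koebe's theorem gives $|X'-\mu|\le\mu/4$, while $|\delta y'|\le\mu/L\le\mu/4$. So all these $s+7$ cycles attract. But $R_\delta$ has degree four, so $R_\delta f$ is of finite type with at most $s+6$ singular values. This contradicts Lemma 2.1. ∎

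For the third tool we pass to prime ends, as in [R] and [PM2]. Let $\gamma\subset W\cap\mathbb C$ be an invariant Jordan curve on which $f$ is topologically conjugate to an irrational rotation. Let $D$ be its bounded side, and fix $w_0\in D$. Composing $e^{2\pi iz}$ with a Riemann map gives a covering
$$\Psi\colon\mathbb H\to D\setminus\{w_0\},$$
and $\mathbb R/\mathbb Z$ becomes the circle of prime ends of $D$. Let $h\colon\mathbb R\to\mathbb R$ be a lift of $(f|\gamma)^{-1}$. Let $\alpha$ be its rotation number, with convergents $p_k/q_k$.

Let $U$ be a disk of radius less than $1/2$ centered on $\mathbb R$. We say that $h^j$ *extends to* $U$ if $h,\dots,h^j$ continue holomorphically to $U$, map $U\cap\mathbb H$ into $\mathbb H$, and satisfy $f\Psi h^{i+1}=\Psi h^i$ there for $i<j$. Each $h^i$ is then univalent on $U$, and each $\Psi h^i$ is univalent on $U\cap\mathbb H$.

The next result follows the pattern of Yoccoz's renormalization [Y2] and of Pérez-Marco's version for maps without cycles [PM1]. Theorem 2.2 replaces their arithmetic hypotheses.

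**Theorem 2.3.** *There is $A=A(s)$ with the following property. Let $k\ge1$, $x\in\mathbb R$, $X_0=h^{q_k}-p_k-\mathrm{id}$ and $d_0=|X_0(x)|$. Suppose that $h^{q_{k+1}}$ extends to $U=B(x,r_0)$, where $r_0>Ad_0$, and that $|X_0/X_0(x)-1|\le1/400$ on $U$. Put*
$$\mathcal O=\bigcup_{0\le i\le q_{k+1}}\Psi h^i(U\cap\mathbb H).$$
*Then at least one of the following holds:*

1. *some $h^j$, $j\ge1$, extends to a disk about $x$ containing a point $z\in U\cap\mathbb H$ with $\Psi h^j(z)=\Psi(z)$, and the cycle $\{\Psi h^i(z):0\le i\le j\}$ lies in $\mathcal O$;*
2. *every $h^j$ extends to $U'=B(x,r_0-Ad_0)$, with $\Psi h^j(U'\cap\mathbb H)\subset\mathcal O$, and $h^{q_n}-p_n\to\mathrm{id}$ uniformly on $U'$.*

*Proof.* Assume that (1) fails, and take $x=0$. Put
$$G_n=h^{q_{k+n}}-p_{k+n},\qquad X_n=G_n-\mathrm{id},\qquad d_n=|X_n(0)|,\qquad Q_n=q_{k+n+1}.$$
We use three standard facts about the order of orbits of a rotation.

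- (a) For $0<j<Q_n$ and $p\in\mathbb Z$, the point $h^j(0)-p$ is not strictly between $G_n^{-1}(0)$ and $G_n(0)$.
- (b) The point $G_{n+1}(0)$ lies between $G_n^{-1}(0)$ and $0$.
- (c) With $a=\lfloor Q_{n+1}/Q_n\rfloor$, the points $G_{n+1}^bG_n(0)$, $0\le b\le a$, move monotonically toward $0$ without crossing it, and the last is $G_{n+2}(0)$.

We prove the following by induction, for radii $r_n\ge5d_0$ to be chosen.

$(I_n)$ *The map $h^{Q_n}$ extends to $B(0,r_n)$, and each $\Psi h^i$, $i\le Q_n$, sends the upper half of this disk into $\mathcal O$. Moreover $|\log(X_n/X_n(0))|\le1/100$ on the disk.*

Assume $(I_n)$. Write $G,X,d$ for $G_n,X_n,d_n$, and put $\tau(z)=r_n-|z|$. Let $K$ be a large constant.

*Step 1: ratios of displacements are nearly constant.* Let $T=h^j-p$, where $0<j\le Q_n$ and $p\in\mathbb Z$, and put $u=(T-\mathrm{id})/X$. Since (1) fails and $\alpha$ is irrational, $T$ has no fixed point in $B(0,r_n)$. We claim that
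$$\tau=\tau(z)\ge Kd\ \text{ and }\ |u(z)|\le3\quad\Longrightarrow\quad|u'(z)|\le Cd/\tau^2.\tag{2.1}$$

First, $|T'(z)|\le100$. Otherwise the image of $B(z,\tau/2)$ would contain the closure of that disk, and $T$ would have a fixed point. By Koebe, $T$ and $TG$ therefore map a disk $B=B(z,c\tau)$ into $B(z,\tau/4)$, which lies in $G(B(z,\tau/2))$.

Next, $TG=GT$ on $B$. Indeed, put $q=q_{k+n}$. The identity $f^q\Psi TG=\Psi T$ holds on the real diameter of $B(0,r_n-2d)$, hence on its upper half. If $TG(w)=G(w')$ with $w\in\mathbb H$, it gives $\Psi T(w)=\Psi(w')$, so $w'=T(w)$. The other points follow by symmetry and continuity.

For $w\in B$ and $\xi=T(w)-w$, commutation yields
$$u(Gw)-u(w)=\frac{X(w)\,[X(w+\xi)-X(w)]-\xi\,[X(w+X(w))-X(w)]}{X(w)\,X(Gw)}.$$
The first order terms in the numerator cancel, and $|X''|\le Cd/\tau^2$. Hence
$$|u(Gw)-u(w)|\le C|u(w)|\,(1+|u(w)|)\,d^2/\tau^2.\tag{2.2}$$
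For any holomorphic function $v$, Taylor's formula gives
$$d\,|v'(w)|\le2|v(Gw)-v(w)|+Cd^2\sup_{[w,Gw]}|v''|.\tag{2.3}$$

On $B$ we have $|u|\le C\tau/d$, so $|u''|\le C/(d\tau)$ on the concentric disk $\frac12B$. By (2.2) and (2.3), $|u'|\le C(1+|u|)/\tau$ on $\frac14B$. Since $|u(z)|\le3$, Gronwall's inequality gives $|u|\le C$ there. Now $|u''|\le C/\tau^2$ on $\frac18B$, and a second use of (2.2) and (2.3) proves (2.1).

Integrate (2.1) along $[0,z]$, where $\tau(z)\ge Kd$. We find that if $|u|\le2$ at either end of this segment, then $u$ varies along it by at most $C/K$.

*Step 2: the Harnack inequality applies.* For $j<Q_n$, fact (a) gives $|u(0)|\ge0.99$. Hence $|u|\ge0.9$ on $\{\tau\ge Kd\}$. If $B'\subset\mathbb H$ is a disk of radius at most $d/4$ in this region, then $\Psi h^j(B')$ misses $\Psi(B')$. Applying iterates of $f$, we see that the sets $\Psi h^j(B')$, $0\le j<Q_n$, are pairwise disjoint.

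For $T=G_{n+1}$, fact (b) gives $|u(0)|\le1.02$. Hence $|u|\le2$ on $\{\tau\ge Kd\}$, and $|X_{n+1}'|\le C/K\le\varepsilon_0$ on $\{\tau\ge2Kd\}$. Theorem 2.2, applied to the rescaled disks $B'$, gives
$$|X_{n+1}'/X_{n+1}|\le C/\min(d,|\operatorname{Im}z|)\qquad(\tau\ge3Kd).$$
The square root of the left side is subharmonic. Averaging it over disks of radius $d$, we get $|X_{n+1}'/X_{n+1}|\le C/d$ for $\tau\ge4Kd$.

*Step 3: the estimate improves.* Let $v$ be a branch of $\log(X_{n+1}/X_n)$. Step 2 gives $|v'|\le C/d$ for $\tau\ge4Kd$. By (2.2), $v(Gz)-v(z)=O(d^2/\tau^2)$ modulo $2\pi i$. This difference is continuous and is real for real $z$, so no multiple of $2\pi i$ occurs.

Cauchy's estimate and (2.3) now give $|v'|\le C/\tau$ for $\tau\ge16Kd$. Repeating them gives $|v'|\le Cd/\tau^2$ for $\tau\ge64Kd$. Therefore $|v(z)-v(0)|\le Cd/\tau(z)$ in this last region.

Put $K_n=K'(n+1)^2$, where $K'\ge64K$ is so large that $\sum C/K_n\le1/200$. The accumulated errors then give $|\log(X_{n+1}/X_{n+1}(0))|\le1/100$ on $B(0,r_n-K_nd_n)$.

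*Step 4: the induction closes.* Facts (b) and (c) give
$$d_{n+1}\le1.02\,d_n,\qquad d_{n+2}\le1.02\,d_{n+1},\qquad d_n\ge d_{n+2}+0.99\,a\,d_{n+1}.$$
Thus $d_{n+2}\le0.51\,d_n$, and $d_n\le2(3/4)^nd_0$ throughout the induction. Set
$$r_{n+1}=r_n-(K_n+2)d_n,\qquad A=5+\sum_{n\ge0}2(K_n+2)(3/4)^n.$$
All the radii are then at least $r_0-Ad_0+5d_0$.

For $b\le a$, the map $G_{n+1}^b$ moves points of $B(0,r_{n+1})$ by less than $2d_n$. Every $j\le Q_{n+1}$ has the form $bQ_n+j'$ with $b\le a$ and $j'<Q_n$, and $h^j$ differs from $h^{j'}G_{n+1}^b$ by an integer. This proves $(I_{n+1})$. Since $d_n\to0$, alternative (2) follows. ∎

*Proof of Theorem 1.2.* The alternatives exclude each other, because an analytic conjugacy extends to an annulus. Take $\Psi(z)=e^{2\pi iz}$. We verify the hypotheses of Theorem 2.3 by the Denjoy–Yoccoz argument [Y2]. Constants may now depend on $f$.

Let $m(y)=|h^{q_k}(y)-p_k-y|$. Let $d=m(x)$ be its minimum and $M$ its maximum. By Denjoy's theorem, $M\to0$ as $k\to\infty$. The first $q_{k+1}$ images of the interval from $y$ to $h^{q_k}(y)-p_k$ have disjoint interiors modulo $1$. Bounded distortion gives $d\,(h^i)'(y)\le Cm(h^iy)$, and hence
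$$\sum_{i\le q_{k+1}}\bigl(d\,(h^i)'(y)\bigr)^2\le CM.$$
Thus the Schwarzian derivatives satisfy $d^2|Sh^j|\le CM$ on $\mathbb R$ for $j\le q_{k+1}$. At a maximum of $|N|$, where $N=(h^j)''/(h^j)'$, we have $Sh^j=-N^2/2$. So $d|N|\le C\sqrt M$.

On $B(0,A+1)$ consider
$$u_j(w)=\frac{h^j(x+dw)-h^j(x)}{d\,(h^j)'(x)}.$$
If $|u_i'|\le2$ for all $i<j$, the corresponding orbits stay within $O(\sqrt M)$ of $\mathbb R$. Then $u_j$ is defined, $|Su_j|\le CM$ and $|u_j''(0)|\le C\sqrt M$. For large $k$ this makes $u_j'$ uniformly close to $1$, so the induction continues up to $j=q_{k+1}$. Also $(h^{q_k})'(x)=1$, by the choice of $x$. Theorem 2.3 therefore applies, with $\mathcal O$ as near to the circle as we wish.

If its first alternative holds for all large $k$, we get cycles off the circle in every neighborhood of it. Otherwise all iterates of $h$ are defined, with bounded imaginary part, on a disk centered on $\mathbb R$. By minimality the same holds on a strip about $\mathbb R$. The functions $h^j-\mathrm{id}-j\alpha$ are then uniformly bounded on a smaller strip. A limit $\Phi$ of the averages of $h^j-j\alpha$ satisfies $\Phi h=\Phi+\alpha$ and $\Phi(z+1)=\Phi(z)+1$. The real zeros of $\Phi'$ form a finite invariant set modulo $1$, so there are none. ∎

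## 3. Siegel disks of unbounded type

Now let $f$ be rational, with a Siegel disk $\Delta$ centered at $\infty$. Let $\theta$ be the linearizing covering from the lower half-plane onto $\Delta\setminus\{\infty\}$, so that
$$\theta(w+1)=\theta(w),\qquad f\theta(w+\alpha)=\theta(w).$$
Take $w_0$ to be a finite pole of $f$. All finite poles lie outside $\overline\Delta$. Put
$$Q=q_{k+1},\qquad \ell=|q_k\alpha-p_k|,\qquad \ell'=|Q\alpha-p_{k+1}|.$$

In this section $\alpha$ has unbounded partial quotients, so $\ell'/\ell\to0$ along a sequence of indices $k$. All limits are taken along a fixed nonprincipal ultrafilter on this sequence, and "for large $k$" refers to that ultrafilter.

Recall that $|n\alpha-p|\ge\ell$ for $0<n<Q$. Also $|n\alpha-np_{k+1}/Q|\le\ell'$ for $0\le n\le Q$, and $Q\ell\to1$. Hence the finite limits of sequences $(n\alpha-p)/\ell$, with $0\le n<Q$ and $p\in\mathbb Z$, are exactly the integers.

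Apply the construction of §2 to $\gamma=\theta(\mathbb R-i\ell)$. Note that $f^{-1}(D)\subset D\setminus\{w_0\}$. Choose $x$ at which $|h^{q_k}(x)-p_k-x|$ takes its minimum $d\le\ell$, and put $\Psi_k(z)=\Psi(x+dz)$. This map is injective on any given bounded set for large $k$.

The collar $\Delta\cap D$ is described by a map $\chi_k$ with $\chi_k(0)=0$ and
$$\Psi_k\chi_k(w)=\theta(t_k-i\ell+\ell w),\qquad 0\le\operatorname{Im}w<1,$$
where $t_k$ is real. By reflection, $\chi_k$ is univalent on $|\operatorname{Im}w|<1$. Our choice of $x$ gives
$$\chi_k(w+1)-\chi_k(w)\ge1\qquad(w\in\mathbb R),\tag{3.1}$$
with equality at $0$ or $-1$. So $\chi_k$ converges to a univalent map $\chi$, whose image $V$ is a neighborhood of the whole real line. Put $b=\chi(i/2)$.

Consider the open set of points of $\mathbb H$ near which
$$f^Q\Psi_k=\Psi_kF_k,\qquad F_k\to\mathrm{id}\ \text{ uniformly}.$$
It contains $V\cap\mathbb H$, because $\ell'/\ell\to0$. Let $E$ be its component containing $V\cap\mathbb H$. The central step of the paper is that $E$ has no boundary in $\mathbb H$.

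**Theorem 3.1.** $E=\mathbb H$.

*Proof.* On any compact part of $E$, for large $k$, the maps
$$g_j=f^{Q-j}\Psi_kF_k^{-1},\qquad 0\le j\le Q,$$
satisfy $f^jg_j=\Psi_k$. They are univalent, with values in $D\setminus\{w_0\}$, and on the collar they are given by the rotation. Uniformly in $j$, the points $g_j(b)$ approach $\partial\Delta$ and $g_j'(b)\to0$. By Koebe's theorem,
$$\max_j\ \sup_{z\in L}|g_j(z)-g_j(b)|\to0\qquad\text{for every compact }L\subset E.\tag{3.2}$$

*Step 1: $E$ is simply connected.* Let $\Lambda\subset E$ be a smooth Jordan curve. By (3.2), the curves $g_j(\Lambda)$ surround no pole. Since $f$ is injective on $g_{j+1}(\Lambda)$, it maps the inside of this curve conformally onto the inside of $g_j(\Lambda)$. Thus $F_k^{-1}$ continues inside $\Lambda$, where it tends to the identity by the maximum principle.

*Step 2: the rotation acts on $E$.* For $0\le n<Q$, lift $g_n=\Psi_kT_k$. On the collar,
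$$T_k\chi_k(w)=\chi_k(w+\nu_k),\qquad\nu_k=(n\alpha-p)/\ell,$$
where $p$ depends on the lift. If $\nu_k\to\nu\in\mathbb Z$, then $T_k$ converges to a univalent map $T^{(\nu)}\colon E\to\mathbb H$, determined by $\nu$. The identity $f^Q\Psi_kT_k=\Psi_kT_kF_k$ shows that $T^{(\nu)}(E)\subset E$. By analytic continuation from the collar, $T^{(\nu)}=G^\nu$ for an automorphism $G$ of $E$ with $G\chi(w)=\chi(w+1)$. A small disk about $b$ wanders under $G$, so $G$ is parabolic or hyperbolic.

These maps account for all close encounters:

(∗) *If $0\le n<Q$ and $g_n(z_k)=\Psi_k(z_k')$, where $z_k\to z\in E$ and $z_k'\to z'\in\mathbb H$, then $z'=G^\nu(z)$ for some integer $\nu$. Moreover $\nu\ne0$ unless $n=0$ for large $k$.*

To see this, choose the lift with $T_k(z_k)=z_k'$. By the Schwarz lemma, $\chi_k(\nu_k+i/2)$ stays in a compact subset of $\mathbb H$. Koebe's theorem bounds its distance from $\chi_k(\nu_k)$ by a constant times its imaginary part. So $\chi_k(\nu_k)$ is bounded, and (3.1) bounds $\nu_k$. Finally, $|\nu_k|\ge1$ when $n\ne0$.

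*Step 3: prime ends in different orbits.* Suppose that $E\ne\mathbb H$. Let $\delta(z)=\operatorname{dist}(z,\partial E)$. The hyperbolic metric of $E$ has density between $1/(2\delta)$ and $2/\delta$, and "ball" will refer to this metric. Put
$$\lambda(z)=\frac{\delta(z)}{\operatorname{Im}z},\qquad m(z)=\inf_{\nu\in\mathbb Z}\lambda(G^\nu z).$$
The function $\log\lambda$ is $4$-Lipschitz for the hyperbolic metric. Koebe's theorem for $\chi$ bounds $\lambda(G^\nu b)$ below. Hence $m$ is positive and $G$-invariant, and $\log m$ is $4$-Lipschitz.

The set $\partial E\cap\mathbb H$ has positive harmonic measure. So uncountably many geodesic rays from $b$ land in $\mathbb H$, and $m\to0$ along each. Fix a large integer $N$. Choose $N$ such rays whose prime ends are not fixed by $G$ and lie in different $G$-orbits. For small $\varepsilon$, take a point $z_i$ on the $i$th ray with $m(z_i)=4\varepsilon$.

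As $\varepsilon\to0$, these points tend to their prime ends. Away from its fixed points, $G$ acts freely and properly discontinuously on the prime end compactification. We may thus fix $\varepsilon<1/100$ so that the closed balls $B_i$ of radius $5$ about $z_i$, and all their $G$-translates, are pairwise disjoint. Replacing $z_i$ by a translate, we may also assume $\lambda(z_i)\le5\varepsilon$.

Let $K_i$ be the closed ball of radius $1/10$ about $z_i$. Then $m>2\varepsilon$ on $K_i$ and on all its translates.

Let $\zeta_i$ be a point of $\partial E$ nearest to $z_i$, and put $\delta_i=|z_i-\zeta_i|$. Note that $\zeta_i\in\mathbb H$. Let $y_i$ be the last point of the segment $[z_i,\zeta_i)$ where $m\ge\varepsilon$. Then $m(y_i)=\varepsilon$ and $\delta(y_i)\ge\delta_i/6$. So the hyperbolic distance from $y_i$ to $z_i$ is between $1/3$ and $4$.

Let $\Omega_i$ be the Euclidean $(\delta_i/100)$-neighborhood of $[y_i,\zeta_i]$. We claim that
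$$m<2\varepsilon\quad\text{on }\overline\Omega_i\cap E.$$
Indeed, a point of $\overline\Omega_i$ with $m\ge2\varepsilon$ has $\delta\ge\delta_i/3$. It then lies within hyperbolic distance $1/15$ of $[y_i,\zeta_i)$, where $m\le\varepsilon$. This contradicts the Lipschitz bound.

For large $k$, (∗) has two consequences.

- (i) The sets $g_j(B_i)$, for $0\le j<Q$ and $1\le i\le N$, are pairwise disjoint.
- (ii) The set $\Psi_k(\Omega_i)$ misses $f^jg_n(K_{i'})$ for all $i,i'$ and all $0\le j,n<Q$.

For (i), apply the smaller of the two iterates of $f$ to a point of intersection, and use the disjointness of the translated balls. For (ii), the set $f^jg_n(K_{i'})$ is either $g_{n-j}(K_{i'})$ or $g_{Q+n-j}(F_kK_{i'})$. An intersection would make some translate of $K_{i'}$ meet $\overline\Omega_i$, which the bounds on $m$ forbid.

*Step 4: one of these prime ends escapes the critical values.* Put
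$$D^*=\overline{\mathbb C}\setminus\bigcup_{i\le N,\ j<Q}g_j(K_i).$$
Let $\mathcal G_{ij}$ be the Green function of $D^*$ with pole $g_j(y_i)$, and let $\omega_{ij}$ be the harmonic measure of $\partial g_j(K_i)$ in $D^*$. Extend both by zero outside $D^*$.

Let $B_i'$ be the closed ball of radius $1/10$ about $y_i$. By (i) and comparison inside $g_j(B_i\setminus K_i)$, we have $\omega_{ij}\ge c$ on $g_j(B_i')$. By Koebe's theorem and comparison with the Green function of $\overline{\mathbb C}\setminus g_j(K_i)$, we have $\mathcal G_{ij}\le C$ on $g_j(\partial B_i')$. These constants are absolute. The maximum principle gives
$$\min(\mathcal G_{ij},1)\le C\omega_{ij}.$$
But $\sum_{i,j}\omega_{ij}\le1$. If $N>Cs$, some $i$ therefore satisfies
$$\sum_{j<Q}\ \sum_v\mathcal G_{ij}(v)\le Cs/N,\tag{3.3}$$
where $v$ runs over the $s$ critical values. We may take the same $i$ for all large $k$.

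We now pull back shrinking disks, a device of Przytycki [Pr]. Let $\xi\colon\mathbb D\to\Omega_i$ be conformal with $\xi(0)=y_i$. Put
$$\rho_0=1,\qquad \rho_{j+1}=\rho_j\exp\Bigl(-\sum_v\mathcal G_{ij}(v)\Bigr).$$
Suppose that $j<Q$ and that the germ of $g_j\xi$ at $0$ continues to $B(0,\rho_j)$. The continuation is univalent, and its image lies in $D^*$ by (ii). If it takes the value $v$ at $w$, monotonicity of Green functions gives $\log(\rho_j/|w|)\le\mathcal G_{ij}(v)$. Thus the image of $B(0,\rho_{j+1})$ contains no critical value, and $g_{j+1}\xi$ continues to that disk.

By (3.3), $g_Q$ continues to $\Omega'=\xi(B(0,e^{-Cs/N}))$. The shape of $\Omega_i$ bounds $|\xi^{-1}(\zeta_i)|$ by an absolute constant less than $1$. So if $N$ was chosen large enough, $\zeta_i\in\Omega'$. Lifting by $\Psi_k$, we obtain continuations of $F_k^{-1}$ from $\Omega'$ into $\mathbb H$. They tend to the identity near $y_i$, hence throughout $\Omega'$. Then $\zeta_i\in E$, a contradiction. ∎

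*Proof of Theorem 1.1 for Siegel disks of unbounded type.* Now $G$ is an automorphism of $\mathbb H$ that maps $\mathbb R$ onto itself without fixed points. It is therefore a translation.

Fix a large $R$ and put $U=B(x,Rd)$. In the rescaled coordinate, for large $k$, the upper half of $U$ is covered by the collar and a fixed compact set $L\subset\mathbb H$. The rotation on the collar and the branches $g_j$ on $L$ show that $h^Q$ extends to $U$. The rescaled map $h^{q_k}-p_k$ tends to the translation $G^{\pm1}$. So Theorem 2.3 applies. By (3.2), $\mathcal O$ lies in any prescribed neighborhood of $\partial\Delta$.

Since $|\chi_k'(0)|$ is bounded, the image of $\chi_k$ has a boundary point in $\mathbb H$ at bounded distance from $0$. The map $\Psi_k$ sends this point to $\partial\Delta$. If $R$ is large, alternative (2) would make a sequence of iterates of $f$ converge to the identity near a point of the Julia set, which is impossible.

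Hence alternative (1) supplies a point $z$ and an integer $j$. The collar contains no periodic point, so $z\in L$ in the rescaled coordinate. If $j<Q$, then (∗) would give a fixed point of a nontrivial translation. Thus $j\ge Q$, and the cycle contains $g_0(z),\dots,g_{Q-1}(z)$.

The curves $\theta(\mathbb R-i\ell/2)$ converge to $\partial\Delta$ in the Hausdorff metric. The numbers $n\alpha$, $0\le n<Q$, are $2\ell$-dense modulo $1$. By Koebe's theorem, the sets $\{g_n(b):0\le n<Q\}$ converge to $\partial\Delta$ as well. By (3.2), and since our cycles lie in $\mathcal O$, they too converge to $\partial\Delta$. Their periods tend to infinity, and a rational map has only finitely many nonrepelling cycles. ∎

## 4. Bounded type and Herman rings

For the remaining rotation numbers we use a result of Zhang [Z].

**Theorem 4.1 (Zhang).** *The boundary of a fixed Siegel disk of bounded type of a rational map of degree at least two is a quasicircle containing a critical point.*

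*Proof of Theorem 1.1 for Siegel disks of bounded type.* Keep the normalization of $\Delta$ and $w_0$, but take $\gamma=\partial\Delta$. Since $\gamma$ is a quasicircle, $h$ is quasisymmetrically conjugate to translation by $\alpha$. Choose $x$ so that $\Psi(x)$ is the image of a critical point $c_0\in\gamma$. Put
$$q=q_k,\qquad d=|h^q(x)-p_k-x|,$$
and rescale by $z\mapsto x+dz$.

Along a subsequence, the rescaled conjugacies converge. Hence the rescaled maps $h^q-p_k$ converge to a quasisymmetric homeomorphism $H$ of $\mathbb R$ without fixed points.

Consider the real points $t$ for which some $\Psi h^j(t)$, $0\le j<q$, is a critical value. For each critical value, these points are $|q_k\alpha-p_k|$-separated in the linearizing coordinate. We may thus assume that, after rescaling, they converge to a discrete set $\Sigma\subset\mathbb R$ containing $0$.

*Each component $J$ of $\mathbb R\setminus\Sigma$ determines a univalent map $H_J\colon\mathbb H\to\mathbb H$ continuing $H|J$.* To prove this we use Poincaré neighborhoods, as in [FM]. Choose a strip $Y=\{0<\operatorname{Im}z<y_0\}$ such that $\Psi(Y)$ contains no critical value. For an interval $I$ put $a(z,I)=1-\omega_{\mathbb H}(z,I)$, where $\omega$ is harmonic measure.

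If $\Psi(I)$ contains no critical value, then $h|I$ continues to a map $Y\to\mathbb H$. The maximum principle gives
$$a(hz,hI)\le1-\omega_Y(z,I)\le a(z,I)+\frac{|I|\operatorname{Im}z}{\pi y_0^2}.$$
Also $\operatorname{Im}z\le\frac12|I|\tan\bigl(\pi a(z,I)/2\bigr)$. So for $\beta<1$ and $I$ short,
$$a(hz,hI)\le(1+C_\beta|I|^2)\,a(z,I)\qquad\text{whenever }a(z,I)\le\beta.\tag{4.1}$$

Let $I$ correspond, before rescaling, to a fixed compact subinterval of $J$. The intervals $h^j(I)$, $j<q$, have bounded overlap modulo $1$, and their lengths tend uniformly to zero. Hence $\sum_j|h^j(I)|^2\to0$. For large $k$, (4.1) can therefore be iterated $q$ times on any given lens $\{a(\cdot,I)<\beta\}$, and the images stay in slightly wider lenses over the intervals $h^j(I)$. After rescaling, these lenses exhaust $\mathbb H$ as $\beta\to1$. Reflection and normality give $H_J$.

Hurwitz's theorem and an application of $f^q$ show that
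$$H_J(z)=H_{J'}(z')\quad\Longrightarrow\quad z=z'.\tag{4.2}$$

Choose components $J_-$ and $J_+$ on opposite sides of $0$. Then $H_{J_-}$ and $H_{J_+}$ have disjoint images. Otherwise, for large $k$, the two branches of $f^{-q}$ would agree somewhere, and so would their first steps. The branches of $f^{-1}$ on $Y$ adjacent to the two sides of $x$ would then coincide. Together with $(f|\overline\Delta)^{-1}$, they would give a single-valued inverse of $f$ on a punctured neighborhood of $f(c_0)$, with values near $c_0$. This is impossible at a critical point.

In particular, neither map is an automorphism. By the Denjoy–Wolff theorem, each has a fixed point in $\mathbb H$, or else a boundary fixed point $\zeta$ with finite nonzero angular derivative. In the second case, every sequence tending nontangentially to $\zeta$ is eventually the image of a sequence tending to $\zeta$. Since the images are disjoint, $\zeta=\infty$ is possible for at most one of the two maps.

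A finite $\zeta$ is impossible. Indeed, put $\xi=H^{-1}(\zeta)\ne\zeta$, and let $J$ be the component containing $(\xi,\xi+2t)$ for small $t>0$. By reflection, $H_J$ is univalent on $B(\xi+t,t)$. Quasisymmetry and Koebe's theorem make $tH'(\xi+t)$ comparable to $H(\xi+t)-\zeta$. So the points $H_J(\xi+t+it/2)$ tend nontangentially to $\zeta$ as $t\to0$. By (4.2), the points $\xi+t+it/2$ would have to tend to $\zeta$, which they do not.

Thus one of the maps $H_{J_\pm}$ has a fixed point in $\mathbb H$. By Hurwitz's theorem it persists for large $k$, and it gives a cycle of $f$. The points of this cycle lie in the $\Psi$-images of lenses of fixed angle over the intervals $h^j(I)$, $j<q$. These intervals shrink and become dense modulo $1$. So the cycles converge to $\partial\Delta$, and all but finitely many are repelling. ∎

*Proof of Theorem 1.1 for Herman rings.* We use Shishikura's surgery [Sh]. Cut the sphere along an invariant analytic curve in the ring. Keep $f$ on the side $U^+$ that contains $\Gamma$. On the other side $U^-$, replace $f$ by a quasiconformal conjugate of the rotation with the same boundary values. Pulling back the invariant conformal structure of $U^-$ and straightening gives a rational map $f_1$ with a Siegel disk.

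This disk is the image of $U^-$ together with the rest of the ring. Indeed, a larger invariant disk would give an open set that meets $\Gamma$ and whose forward $f$-orbit stays in $U^+$, contrary to Montel's theorem. For the same reason $f_1$ has degree at least two.

The cycles of $f_1$ already constructed converge to the image of $\Gamma$. They eventually lie in the image of $U^+$, so they correspond to cycles of $f$ converging to $\Gamma$. Once more, all but finitely many are repelling. ∎

## References

[ABC] A. Avila, X. Buff and A. Chéritat, *Siegel disks with smooth boundaries*, Acta Math. **193** (2004).

[AC] A. Avila and D. Cheraghi, *Statistical properties of quadratic polynomials with a neutral fixed point*, J. Eur. Math. Soc. **20** (2018); arXiv:1211.4505.

[DL] D. Dudko and M. Lyubich, *Uniform a priori bounds for neutral renormalization*, preprint, 2022.

[DLZ] D. Dudko, Y. Luo and R. Zhang, *Multicritical pseudo-Siegel bounds and the optimality of the Brjuno condition for all neutral polynomials*, arXiv:2610.37468.

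[FM] E. de Faria and W. de Melo, *Rigidity of critical circle mappings II*, J. Amer. Math. Soc. **13** (2000).

[PM1] R. Pérez-Marco, *Sur les dynamiques holomorphes non linéarisables et une conjecture de V. I. Arnold*, Ann. Sci. École Norm. Sup. **26** (1993), 565–644.

[PM2] R. Pérez-Marco, *Fixed points and circle maps*, Acta Math. **179** (1997).

[Po] Ch. Pommerenke, *Boundary behaviour of conformal maps*, Springer, 1992.

[Pr] F. Przytycki, *Iterations of holomorphic Collet–Eckmann maps: conformal and invariant measures*, Trans. Amer. Math. Soc. **350** (1998).

[R] J. T. Rogers, Jr., *Is the boundary of a Siegel disk a Jordan curve?*, Bull. Amer. Math. Soc. **27** (1992), 284–287.

[Sh] M. Shishikura, *On the quasiconformal surgery of rational functions*, Ann. Sci. École Norm. Sup. **20** (1987).

[Su] D. Sullivan, *Quasiconformal homeomorphisms and dynamics I*, Ann. of Math. **122** (1985).

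[Y1] J.-C. Yoccoz, *Petits diviseurs en dimension 1*, Astérisque **231** (1995).

[Y2] J.-C. Yoccoz, *Analytic linearization of circle diffeomorphisms*, in Lecture Notes in Math. **1784**, Springer, 2002.

[Z] G. Zhang, *All bounded type Siegel disks of rational maps are quasi-disks*, Invent. Math. **185** (2011).
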